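\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cY{{\mathcal Y}}
\def\one{{\mathbf 1}}
\def\Gr{\operatorname{Gr}}
\def\im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Dimensionally proper Weierstrass points of large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A numerical semigroup of genus $g$ can occur at a dimensionally proper
Weierstrass point only if its weight is at most $3g-2$ and its largest gap
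$F$ is less than twice its multiplicity $m$. We show that these conditions
are asymptotically sufficient. Given $\epsilon>0$, every semigroup of large
genus with weight at most $(3-\epsilon)g$ and $F\leq(2-\epsilon)m$ is a
Weierstrass semigroup, and occurs in the expected codimension. The existence
theorems of Eisenbud--Harris and Komeda reach weight $g-1$. We also prove
that dimensional properness is preserved by Littlewood--Richardson products.
\end{abstract}

\maketitle

\section{Introduction}

Hurwitz \cite{hur} asked which numerical semigroups occur as the set of pole
orders at a point of a smooth curve. Buchweitz \cite{buc} showed that not
all do, and no general answer is in sight. A more tractable question is
which semigroups occur as often as a dimension count predicts. A semigroup
of genus $g$ and weight $w$ is expected to define a locus of codimension $w$
in $\cM_{g,1}$, and Eisenbud and Harris \cite{eh87} call a Weierstrass point
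dimensionally proper if this expectation is correct near it. Two conditions
are necessary for such a point to exist. First, $w\leq 3g-2$. Second, as
they proved, the semigroup must be primitive: its largest gap $F$ and its
least positive element $m$ must satisfy $F<2m$.

In the other direction, Eisenbud and Harris constructed dimensionally proper
points for all primitive semigroups with $w\leq g-2$, and Komeda \cite{kom}
added the case $w=g-1$. Pflueger \cite{pf1} extended these results to
nonprimitive semigroups by introducing an effective weight, which agrees
with $w$ in the primitive case; his bound is again $g-1$. The underlying
induction attaches one elliptic curve at a time, and each of these gains
one unit of weight. Beyond this range, existence appears to be known only
for special families.

We prove that the two necessary conditions are asymptotically sufficient.
\emph{For every $\epsilon>0$ and all sufficiently large $g$, every numerical
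semigroup of genus $g$ with
$$w\leq(3-\epsilon)g\qquad\text{and}\qquad F\leq(2-\epsilon)m$$
is the semigroup of a dimensionally proper Weierstrass point} (Corollary
\ref{cor:semigroups}). Neither the $3$ nor the $2$ can be increased. Nor can
the second inequality be replaced by $F<2m$; see Example
\ref{ex:buchweitz}. If gap sequences are recorded as partitions, the result
determines asymptotically, for every partition, the least genus in which it
is dimensionally proper (Corollary \ref{cor:threshold}).

The proof uses two degenerations, both smoothed by a dimension count for
limit linear series. In the first, two Weierstrass points are joined by a
rational curve. Schubert calculus on that curve, in the manner of
\cite{eh83}, shows that dimensionally proper partitions are closed under
Littlewood--Richardson products. This plays the role that subadditivity
plays in Pflueger's work \cite{pf2} on negative Brill--Noether numbers. In
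the second, we attach a curve of fixed large genus $\gamma$ on which all but
five moduli have been spent, and gain $3\gamma-6$ units of weight. We find
this curve using Betti coordinates, adapting an argument of Andr\'e, Corvaja
and Zannier \cite{acz}. The second construction requires that the gaps avoid
certain linear relations. However, the first makes the set of attainable
limit shapes convex, and convexity lets us choose where to apply the second.

We collect background material in \S\ref{sec:prelims}. In
\S\ref{sec:proper} we state the main theorem and prove the product rule.
The curves to be attached are constructed in \S\ref{sec:twice}, and in
\S\ref{sec:long} we use them to treat partitions made of boundedly many long
rows and columns. The main theorem is deduced in \S\ref{sec:general}, and
\S\ref{sec:exs} contains examples.

\section{Preliminaries}\label{sec:prelims}

We work over $\CC$. We call a divisor effective if its linear system is
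nonempty. A partition $\lambda$ is identified with its Young diagram; its
transpose is $\lambda'$ and its size is $|\lambda|$.

If $\lambda$ has at most $g$ rows, set
$$G_g(\lambda)=\{\lambda_i+g+1-i: 1\leq i\leq g\}.$$
The gap set of a numerical semigroup of genus $g\geq1$ is $G_g(\lambda)$ for
a unique $\lambda$, and then
\begin{equation}\label{eq:dictionary}
w=|\lambda|,\qquad F=g+\lambda_1,\qquad m=g+1-\lambda'_1.
\end{equation}
Let $\cM_{g,1}^\lambda$ be the locus of pointed curves with gap set
$G_g(\lambda)$. Thus the holomorphic differentials vanish at the marked
point to the orders $G_g(\lambda)-1$.

\begin{defn} A partition $\lambda$ is \textbf{proper in genus $g$} if
$\cM_{g,1}^\lambda$ has a point at which its codimension in $\cM_{g,1}$ is
$|\lambda|$. Such a point is \textbf{dimensionally proper}.
\end{defn}

By the Corollary on p.~497 of \cite{eh87}, the semigroup of a dimensionally
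proper point is primitive. So if $\lambda$ is proper in genus $g$, then
\begin{equation}\label{eq:necessary}
|\lambda|\leq 3g-2\qquad\text{and}\qquad\lambda_1+2\lambda'_1\leq g+1.
\end{equation}

We use the regeneration theorem of Eisenbud and Harris in the following
form.

\begin{prop}\label{prop:regen} Let $X$ be a stable one-pointed curve of
compact type, of genus $g$, with $\delta$ nodes. Suppose that $X$ carries a
refined limit $\mathfrak g^{g-1}_{2g-2}$ with vanishing orders
$G_g(\lambda)-1$ at the marked point. Consider the deformations of the curve
and the series which preserve all the nodes, as well as the vanishing orders
at the nodes and at the marked point. If these form a space of dimension at
most $3g-2-\delta-|\lambda|$, then $\lambda$ is proper in genus $g$.
\end{prop}

\begin{proof} Let $B$ be the base of a versal deformation of $X$, of
dimension $3g-2$. By \S3 of \cite{eh86} (see also Theorem 5.49 of
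\cite{hm}), there is a $B$-scheme $\cG$ parametrizing refined limit series
with at least the given vanishing at the marked point, and each component of
$\cG$ has dimension at least $3g-2-|\lambda|$. Vanishing orders are upper
semicontinuous, and those on the two sides of a node are complementary.
Hence, near our point, the space in the statement is cut out in $\cG$ by the
equations of the $\delta$ boundary divisors of $B$. It follows that $\cG$
has local dimension exactly $3g-2-|\lambda|$, and that its restriction to
each boundary divisor has smaller dimension. A general nearby point of $\cG$
is therefore the canonical series of a smooth curve, and gives a
dimensionally proper point of $\cM_{g,1}^\lambda$.
\end{proof}

The aspects on the tails of our curves will always be the following ones.

\begin{lem}\label{lem:tail} Let $g=h+k$ with $h,k\geq1$. A smooth pointed
curve $(C,P)$ of genus $h$ carries a $\mathfrak g^{g-1}_{2g-2}$ with
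vanishing orders
$$\{k-1,\dots,2k-2\}\cup(G_h(\mu)+2k-1)$$
at $P$ if and only if $(C,P)\in\cM_{h,1}^\mu$, and the series is then
unique. The complementary orders across a node are
\begin{equation}\label{eq:complement}
(2h-1-G_h(\mu))\cup\{2h,\dots,2h+k-1\}.
\end{equation}
\end{lem}

\begin{proof} Such a series has $h$ independent sections vanishing to order
at least $2k$, so its line bundle is $K_C+2kP$. For dimension reasons its
space of sections is then $H^0(K_C+(k+1)P)$. This space has the stated
orders exactly when the gap set is $G_h(\mu)$.
\end{proof}

Let $s_\theta$ be the Schur function of a skew diagram $\theta$, so that
$s_{\lambda/\mu}=\sum_\nu c^\lambda_{\mu\nu}s_\nu$, where the
$c^\lambda_{\mu\nu}$ are the Littlewood--Richardson coefficients. Let $\rho$
and $\kappa$ be the partitions formed by the row lengths and the column
lengths of $\theta$. Then $s_\theta$ contains both $s_\rho$ and
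$s_{\kappa'}$. Indeed, numbering each column $1,2,\dots$ from the top gives
a Littlewood--Richardson tableau of content $\kappa'$, and the other
assertion follows by transposing. In particular, $s_\mu s_\nu$ always
contains $s_{\mu+\nu}$.

Finally, we need a classical fact about theta functions.

\begin{prop}\label{prop:theta} For $n\geq2$, no translate of the theta
divisor of a Jacobian contains a coset of the $n$-torsion subgroup.
\end{prop}

This says that the functions $\vartheta[a;b](nz)$, with characteristics
$a,b$ of denominator $n$, have no common zero; see \S II.1 of \cite{mum}.

\section{Dimensionally proper partitions}\label{sec:proper}

We first state the main theorem and its consequences. Its proof is completed
in \S\ref{sec:general}.

\begin{thm}\label{thm:main} For every $\epsilon>0$ there is a $g_0$ such
that for $g\geq g_0$, every partition $\lambda$ with
$$|\lambda|\leq(3-\epsilon)g\qquad\text{and}\qquad
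\lambda_1+2\lambda'_1\leq(1-\epsilon)g$$
is proper in genus $g$.
\end{thm}

\begin{cor}\label{cor:semigroups} Given $\epsilon>0$, every numerical
semigroup of sufficiently large genus $g$ with $w\leq(3-\epsilon)g$ and
$F\leq(2-\epsilon)m$ is the semigroup of a dimensionally proper Weierstrass
point.
\end{cor}

\begin{proof} Since $F\geq g$, we have $m\geq g/2$. By
\eqref{eq:dictionary}, $\lambda_1+2\lambda'_1=g+2-(2m-F)$, which is at most
$(1-\epsilon/3)g$ for large $g$.
\end{proof}

Comparing Theorem \ref{thm:main} with \eqref{eq:necessary} gives a statement
with no hypothesis on the partition.

\begin{cor}\label{cor:threshold} As $|\lambda|\to\infty$, the least genus in
which $\lambda$ is proper is
$$(1+o(1))\max\{|\lambda|/3,\ \lambda_1+2\lambda'_1\}.$$
\end{cor}

The rest of this section establishes two formal properties of properness.
The first is a standard dimension argument.

\begin{prop}\label{prop:down} If $\lambda$ is proper in genus $g$, then so
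is every $\mu\subseteq\lambda$.
\end{prop}

\begin{proof} Over an \'etale chart of $\cM_{g,1}$, let $\widetilde B$ be
the bundle of isomorphisms $H^0(K_C|_{(2g-1)P})\cong\CC^{2g-1}$ carrying the
filtration by vanishing order to the standard flag. The subspace $H^0(K_C)$
defines a morphism $f:\widetilde B\to\Gr(g,2g-1)$, equivariant for the Borel
subgroup. The locus $\cM_{g,1}^\nu$ corresponds to the preimage of the
Schubert cell indexed by $\nu$, which is an orbit of codimension $|\nu|$.
Thus a point is dimensionally proper exactly when the fiber of $f$ has local
dimension $\dim\widetilde B-\dim\Gr(g,2g-1)$ there. The source and target
are smooth, so in a neighborhood of such a point $f$ is open and all its
fibers have this dimension (Corollary 5.1 and Proposition 3.7 of
\cite{oss}). Since the cell of $\lambda$ lies in the closure of the cell of
$\mu$, the result follows.
\end{proof}

\begin{thm}\label{thm:lr} Suppose that $\mu$ is proper in genus $h$, that
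$\nu$ is proper in genus $k$, and that $c^\lambda_{\mu\nu}\neq0$. Then
$\lambda$ is proper in genus $g=h+k$.
\end{thm}

\begin{proof} Attach dimensionally proper pointed curves for $\mu$ and $\nu$
to $\PP^1$ at points $R_1,R_2$, and mark a third point $Q\in\PP^1$. On the
tails we use the aspects of Lemma \ref{lem:tail}. On $\PP^1$ we need a
$g$-dimensional subspace
$$V\subseteq A:=H^0(K_{\PP^1}+2hR_1+2kR_2)$$
with orders \eqref{eq:complement} at $R_1$, the analogous orders at $R_2$,
and orders $G_g(\lambda)-1$ at $Q$. The three ramification weights are
$$h(g-1)-|\mu|,\qquad k(g-1)-|\nu|,\qquad|\lambda|.$$
Their sum is $g(g-1)$, which by the Pl\"ucker formula is the total
ramification of $V$. So any $V$ with at least these orders has exactly these
orders and is unramified elsewhere. There are only finitely many such $V$,
because they form a closed subset of $\Gr(g,A)$ missing the ample divisor of
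series ramified at a given fourth point.

To see that one exists, set $A_1=H^0(K_{\PP^1}+2hR_1)$ and
$A_2=H^0(K_{\PP^1}+2kR_2)$, so that $A_1\oplus A_2\subseteq A$. Let
$X_\mu\subseteq\Gr(h,A_1)$ be the closure of the set of subspaces with pole
orders $G_h(\mu)+1$. It is a Schubert variety of dimension $|\mu|$, dual to
the Schubert class $\sigma_\mu$. Define $X_\nu\subseteq\Gr(k,A_2)$ in the
same way. For $V_1\in X_\mu$ and $V_2\in X_\nu$, the space $V_1\oplus V_2$
has at least the required orders at $R_1$ and $R_2$. The condition at $Q$
has class $\sigma_\lambda$, which is $s_\lambda$ evaluated on the Chern
roots of the dual tautological subbundle. Its pullback under the direct sum
map is therefore
$\sum c^\lambda_{\alpha\beta}\,\sigma_\alpha\times\sigma_\beta$. This has
degree $c^\lambda_{\mu\nu}\neq0$ on $X_\mu\times X_\nu$, so $V$ exists.

By Lemma \ref{lem:tail}, the space of deformations in Proposition
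\ref{prop:regen} has dimension
$(3h-2-|\mu|)+(3k-2-|\nu|)=3g-4-|\lambda|$, as required.
\end{proof}

The empty partition is proper in genus $1$, and $(1)$ is proper in genus
$2$. Hence we obtain:

\begin{cor}\label{cor:box} If $\mu$ is proper in genus $h$ and
$\mu\subseteq\lambda$, then $\lambda$ is proper in every genus
$g\geq h+2(|\lambda|-|\mu|)$.
\end{cor}

\begin{notn}\label{notn:hook} Given $p,q\geq3$, set $N=p+q$ and
$$\Delta=\{x\in\RR^N:x_1\geq\dots\geq x_p\geq0,\
x_{p+1}\geq\dots\geq x_N\geq0\}.$$
For $e\in\Delta\cap\ZZ^N$, let $\Lambda(e)$ be obtained from the rectangle
with $p$ rows and $q$ columns by lengthening the $i$th row by $e_i$ and the
$j$th column by $e_{p+j}$. We call $1,\dots,p$ the \textbf{row indices} and
$p+1,\dots,N$ the \textbf{column indices}.
\end{notn}

\begin{cor}\label{cor:add} Suppose that $\mu$ is proper in genus $h$ and
$\Lambda(e)$ is proper in genus $k$. Let $\lambda/\mu$ be the union of skew
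diagrams $\theta_1,\theta_2$ with no row or column in common. Suppose that
the row lengths of $\theta_1$ form a partition
$\rho\subseteq(e_1,\dots,e_p)$, and the column lengths of $\theta_2$ form a
partition $\kappa\subseteq(e_{p+1},\dots,e_N)$. Then $\lambda$ is proper in
genus $h+k$.
\end{cor}

\begin{proof} The function $s_{\lambda/\mu}=s_{\theta_1}s_{\theta_2}$
contains $s_\rho s_{\kappa'}$, and hence $s_{\rho+\kappa'}$. Since
$\rho+\kappa'\subseteq\Lambda(e)$, we may apply Proposition \ref{prop:down}
and Theorem \ref{thm:lr}.
\end{proof}

\section{Twice-marked curves}\label{sec:twice}

Throughout this section we fix $d\geq6$ and set
\begin{equation}\label{eq:gamma}
\gamma=\binom{d-1}{2},\qquad\ell=\gamma-2.
\end{equation}
We consider smooth curves $D$ of genus $\gamma$ with distinct points $P,Q$,
neither of which is a Weierstrass point.

\begin{defn}\label{def:break} An integer $a\geq0$ is a \textbf{break} of
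$(D,P,Q)$ if $(\gamma+a)Q-(a+1)P$ is not effective. We say that $(D,P,Q)$
has
\begin{itemize}
\item a \textbf{row at $a$} if $K_D+(a+1)P-(a+2\gamma-3)Q$ is effective, and
$a-1$ and $a+\ell$ are breaks;
\item a \textbf{column at $a$} if $(a+2)Q-aP$ is effective, and $a-\ell-1$
and $a$ are breaks.
\end{itemize}
\end{defn}

The last two divisors have degree $2$, so a row or a column should impose
$\ell$ conditions on $(D,P,Q)$. We will see in \S\ref{sec:long} that it
lengthens a row or a column of a partition by $\ell$. Our aim is to impose
three of them at once, together with breaks at other prescribed places.

\begin{defn}\label{def:admissible} Let $\xi_0,\dots,\xi_N$ be positive real
numbers. A three-element set $J\subseteq\{1,\dots,N\}$ is
\textbf{admissible} for $\xi$ if the lattice of integer relations
$\sum_{j=0}^Nm_j\xi_j=0$ is zero, or is generated by a single vector $(m_j)$
satisfying one of the following:
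\begin{itemize}
\item[(a)] $m_j\neq0$ for at least two indices
$j\in\{0,\dots,N\}\smallsetminus J$;
\item[(b)] $m_j=0$ for all $j\notin J\cup\{0\}$, and $|m_0|\geq2$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:curves} Let $J$ be admissible for $\xi$, and assign
to each $j\in J$ the type ``row'' or ``column.'' Let $(h,a_0,\dots,a_N)$ run
through a sequence of integer vectors with $h\to\infty$ and
$a_j/h\to\xi_j$. Then for infinitely many terms of the sequence there is a
triple $(D,P,Q)$ such that
\begin{itemize}
\item[(I)] for each $j\in J$, it has a row or a column at $a_j$, according
to the type of $j$;
\item[(II)] $a_0$ is a break, and so are $a_j-1$ and $a_j$ for all
$j\notin J\cup\{0\}$;
\item[(III)] the locus in $\cM_{\gamma,2}$ where {\rm(I)} holds has
dimension at most $3\gamma-1-3\ell=5$ at $(D,P,Q)$.
\end{itemize}
\end{prop}

The proof rests on a transversality statement, for which we need some
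notation. Let $\cY$ be the eightfold fiber product, over Teichm\"uller space,
of the universal cover of the universal curve of genus $\gamma$. This is a
connected, simply connected complex manifold of dimension $3\gamma+5$. A
point $y\in\cY$ determines a curve $D$, points $P,Q$, and divisors
$E_j=z_j+z'_j$ for $j\in J$. Set
$$M_j=\begin{cases}K_D-E_j+P-(2\gamma-3)Q&\text{if $j$ has type row,}\\
E_j-2Q&\text{if $j$ has type column.}\end{cases}$$
Then $a(Q-P)\sim M_j$ says precisely that the corresponding divisor of
degree $2$ in Definition \ref{def:break} is equivalent to $E_j$.

Write the Jacobian of $D$ as $\CC^\gamma/(\ZZ^\gamma+\Omega\ZZ^\gamma)$, and
lift the classes $Q-P$ and $M_j$ to holomorphic maps
$u,u_j:\cY\to\CC^\gamma$. The \textbf{Betti coordinates} of a vector
$\alpha+\Omega\beta$, with $\alpha,\beta$ real, are $(\alpha,\beta)$. Let
$b,b_j:\cY\to\RR^{2\gamma}$ be the Betti coordinates of $u,u_j$. These maps
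are real analytic.

\begin{lem}\label{lem:betti} The map
$$\cY\times\RR^{2\gamma}\to(\RR^{2\gamma})^4,\qquad
(y,w)\mapsto\big(b(y),\,(b_j(y)-\xi_jw)_{j\in J}\big)$$
is a submersion at $(y,w)$ for all $w$ and all $y$ in a dense open subset of
$\cY$.
\end{lem}

The last step of the proof, which separates holomorphic and antiholomorphic
variables, is the device used for Theorem 2.2.1 of \cite{acz}. We give it in
full, since the $\xi_j$ need not be rational.

\begin{proof} Relabel so that $J=\{1,2,3\}$, and set
$$v_1=u,\qquad v_2=u_2-(\xi_2/\xi_1)u_1,\qquad v_3=u_3-(\xi_3/\xi_1)u_1.$$
After eliminating $w$, we must show that the Betti coordinates of
$v=(v_1,v_2,v_3)$ define a submersion. By analyticity, it suffices to do so
at one point. For $c=(c_1,c_2,c_3)\in(\CC^\gamma)^3$, consider the
$\CC$-linear map
$$L(y,c)=(dv_j-d\Omega\cdot c_j)_{j=1,2,3}:T_y\cY\to(\CC^\gamma)^3.$$
If $v_j=\alpha_j+\Omega\beta_j$, then
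$d\alpha_j+\Omega\,d\beta_j=dv_j-d\Omega\cdot\beta_j$. So we need a point
$y$ at which $L(y,\beta(y))$ is surjective, where
$\beta_j=(\im\Omega)^{-1}\im v_j$.

We work over a general plane curve $D=\{f=0\}$ of degree $d$. Let
$\eta_1,\eta_2,\eta_3\in H^0(K_D)$ be given by the powers $X_j^{d-3}$ of the
coordinates. We claim that every relation $\sum\omega_j\eta_j=0$ with
$\omega_j\in H^0(K_D)$ has the form
\begin{equation}\label{eq:koszul}
\omega_1=t_3\eta_2+t_2\eta_3,\qquad\omega_2=-t_3\eta_1+t_1\eta_3,\qquad
\omega_3=-t_2\eta_1-t_1\eta_2
\end{equation}
with $t_i\in\CC$. Indeed, it lifts to a polynomial identity
$\sum\omega_jX_j^{d-3}=ff_1$ with $\deg f_1=d-6$. The quotient of the
polynomial ring by the $X_j^{d-3}$ is the cohomology ring of
$(\PP^{d-4})^3$. By hard Lefschetz, as in \cite{sta}, multiplication by
$(X_1+X_2+X_3)^d$ is injective on its part of degree $d-6$. The same then
holds for general $f$, so $f_1=0$. The claim follows because the $X_j^{d-3}$
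form a regular sequence.

Next we find one pair $(y,c)$ for which $L(y,c)$ is surjective. Take $y$
general in the fiber $\cY_D$ over a point of Teichm\"uller space representing
$D$. Let $c_j$ be the coordinate vector of $\eta_j$ in the normalized basis
of differentials. Split $T_y\cY$ into the vertical subspace and a
complement, which we identify with $H^1(T_D)$. Divide the restriction of
$L(y,Rc)$ to the complement by $R$, and let $R\to\infty$. The limit is $dv$
on vertical vectors and $-d\Omega\cdot c$ on the complement.

A linear form annihilating the image of this limit is a triple
$(\omega_1,\omega_2,\omega_3)$ of holomorphic differentials. The
codifferential of the period map is multiplication of differentials, so the
complement gives $\sum\omega_j\eta_j=0$, and hence \eqref{eq:koszul}. Moving
$z_2,z'_2,z_3$ gives $\omega_2(z_2)=\omega_2(z'_2)=\omega_3(z_3)=0$. These
points are general, so first $t_1=t_3=0$ and then $t_2=0$. Thus the limit is
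surjective, and so is $L(y,Rc)$ for large $R$.

Finally, suppose that $L(y,\beta(y))$ is nowhere surjective on $\cY_D$. On
the connected manifold $\cY_D\times\cY_D$, the expression
$$\textstyle\bigwedge^{3\gamma}
L\Big(y,\,(2i\im\Omega)^{-1}\big(v(y)-\overline{v(y')}\big)\Big)$$
is holomorphic in $y$, antiholomorphic in $y'$, and zero on the diagonal. It
therefore vanishes identically. Deck transformations applied to $z_2$ and
$z_3$ translate $v_2$ and $v_3$ independently by all periods and fix $v_1$.
Those applied to $Q$ translate $v_1$ by all periods. Since the period
lattice is Zariski dense in $\CC^\gamma$, the values of $v$ on $\cY_D$ are
Zariski dense in $(\CC^\gamma)^3$, as are their conjugates. But
$\bigwedge^{3\gamma}L(y,c)$ is polynomial in $c$. So it vanishes for all
$y\in\cY_D$ and all $c$, contrary to the previous paragraph.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curves}]
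Choose $y^*$ in the open set of Lemma \ref{lem:betti} such that $P,Q$ are
distinct and are not Weierstrass points, and
\begin{equation}\label{eq:generic}
E_j+\ell P-Q\quad\text{and}\quad E_j+\ell Q-P\quad\text{are not effective,
for all }j\in J.
\end{equation}
These conditions are open. They hold for general points on any $D$, since
then $h^0(E_j+\ell P)=h^0(E_j+\ell Q)=1$. If $a(Q-P)\sim M_j$, the two
divisors in \eqref{eq:generic} are, up to Serre duality, those defining the
two breaks required in Definition \ref{def:break}. So near $y^*$, condition
(I) follows from the equivalences $a_j(Q-P)\sim M_j$.

Use Betti coordinates to identify each Jacobian with
$\TT=\RR^{2\gamma}/\ZZ^{2\gamma}$. Let $\Theta_y\subseteq\TT$ consist of the
classes $M$ for which $M+\gamma Q-P$ is effective. It is a translate of the
theta divisor, and $a$ is a break exactly when $ab(y)\notin\Theta_y$. Put
$Z_0(y)=\Theta_y$, and $Z_j(y)=\Theta_y\cup(\Theta_y+b(y))$ for
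$j\notin J\cup\{0\}$. These sets are nowhere dense in $\TT$, and form closed
subsets of $\cY\times\TT$ as $y$ varies. Condition (II) says that
$a_jb(y)\notin Z_j(y)$ for all $j\notin J$.

Set $b^*=b(y^*)$, and pass to a subsequence along which each $a_jb^*$
converges in $\TT$, say to $\tau_j$. Let $\Sigma\subseteq\TT^{N+1}$ be the
closure of $\{(\tau_j+\xi_jw)_j:w\in\RR^{2\gamma}\}$. By Kronecker's
theorem, $\Sigma$ is all of $\TT^{N+1}$ if $\xi$ has no relation. Otherwise
it is defined by $\sum m_j\zeta_j=\sum m_j\tau_j$. We claim that there is a
$\zeta\in\Sigma$ with
$$\zeta_j=b_j(y^*)\ \text{ for }j\in J,\qquad
\zeta_j\notin Z_j(y^*)\ \text{ for }j\notin J.$$
This is clear if there is no relation. In case (a) of Definition
\ref{def:admissible}, take distinct $i,i'\notin J$ with $m_im_{i'}\neq0$,
and choose all the other coordinates as required. Any solution
$(\zeta_i,\zeta_{i'})$ of the remaining equation can be translated by
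$(m_{i'}w,-m_iw)$, and a general $w$ works. In case (b), once the other
coordinates are chosen, $\zeta_0$ ranges over a coset of the $|m_0|$-torsion,
and Proposition \ref{prop:theta} applies. This proves the claim.

Now consider the maps $\cY\times\RR^{2\gamma}\to\RR^{2\gamma}\times\TT^3$
given by
\begin{align*}
\Phi(y,w)&=\big(b(y)-b^*,\ (b_j(y)-\tau_j-\xi_jw)_{j\in J}\big),\\
\Phi_h(y,w)&=\big(b(y)-b^*-w/h,\ (b_j(y)-a_jb^*-(a_j/h)w)_{j\in J}\big).
\end{align*}
Choose $w^*$ with $(\tau_j+\xi_jw^*)_j$ very close to $\zeta$. The map of
Lemma \ref{lem:betti} is open near $(y^*,0)$. Hence $\Phi$ has a zero
$(y^\circ,w^\circ)$ with $(y^\circ,w^\circ-w^*)$ as close as we like to
$(y^*,0)$. We may thus assume that $y^\circ$ satisfies all the conditions
imposed on $y^*$, and that $\tau_j+\xi_jw^\circ\notin Z_j(y^\circ)$ for
$j\notin J$.

Along our subsequence, $\Phi_h$ converges to $\Phi$ in the $C^1$ topology on
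compact sets, and $\Phi$ is a submersion at $(y^\circ,w^\circ)$. So for
large $h$ there are zeros $(y_h,w_h)\to(y^\circ,w^\circ)$ of $\Phi_h$, at
which $\Phi_h$ is a submersion. Since $b(y_h)=b^*+w_h/h$, for every $j$ we
have
$$a_jb(y_h)=a_jb^*+(a_j/h)w_h\longrightarrow\tau_j+\xi_jw^\circ
\quad\text{in }\TT.$$
This gives (II) for large $h$. For $j\in J$ the left side equals $b_j(y_h)$,
which gives (I).

Finally, the zero set of $\Phi_h$ is the graph of $w=h(b(y)-b^*)$ over the
complex analytic set $W\subseteq\cY$ defined by $a_j(Q-P)\sim M_j$ for
$j\in J$. So $W$ has real codimension $6\gamma$ at $y_h$, that is, complex
dimension $5$. By \eqref{eq:generic} we have $h^0(E_j)=1$. Hence on any
nearby triple satisfying (I), the effective divisors of degree $2$ are close
to the $E_j$. The locus in (III) is therefore locally the image of a
neighborhood of $y_h$ in $W$, and (III) follows.
\end{proof}

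\section{Long rows and columns}\label{sec:long}

Fix $p,q\geq3$, and use Notation \ref{notn:hook}. Set
$$\Pi=\Big\{x\in\Delta:\ x_1+2x_{p+1}\leq1,\ \sum_jx_j\leq3\Big\}.$$
Let $\Gamma\subseteq\Delta$ be the closure of the set of vectors $e/h$ such
that $\Lambda(e)$ is proper in genus $h$. This section is devoted to the
following statement.

\begin{prop}\label{prop:long} We have $\Pi\subseteq\Gamma$.
\end{prop}

To locate the gaps of $\Lambda(e)$ in genus $h$, put
$$a_0=h+q-p,\qquad a_i=h+q+1-i+e_i,\qquad a_{p+j}=h-p+j-e_{p+j}$$
for $1\leq i\leq p$ and $1\leq j\leq q$. Then
\begin{equation}\label{eq:gaps}
G_h(\Lambda(e))=\big(\{1,\dots,a_0\}\smallsetminus\{a_{p+1},\dots,a_N\}\big)
\cup\{a_1,\dots,a_p\}.
\end{equation}
If $h\to\infty$ and $e/h\to x$, then $a_j/h\to\xi_j(x)$. Here $\xi_0(x)=1$,
while $\xi_j(x)=1+x_j$ for a row index and $\xi_j(x)=1-x_j$ for a column
index. For $x$ in the interior of $\Pi$, these numbers are positive and
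distinct. We write $\one_J\in\ZZ^N$ for the indicator vector of $J$.

\begin{lem}\label{lem:attach} Let $x$ be an interior point of $\Pi$, let $J$
be admissible for $\xi(x)$, and let $\gamma,\ell$ be as in
\eqref{eq:gamma}. There are a neighborhood $O$ of $x$ and an integer $h_0$
with the following property. If $h\geq h_0$, $e/h\in O$, and $\Lambda(e)$ is
proper in genus $h$, then $\Lambda(e+\ell\one_J)$ is proper in genus
$h+\gamma$.
\end{lem}

\begin{proof} Otherwise there is a sequence of counterexamples with
$h\to\infty$ and $e/h\to x$. Give each $j\in J$ the type of its index. By
Proposition \ref{prop:curves}, we can choose a counterexample with $h$
arbitrarily large for which there is a triple $(D,P,Q)$ satisfying
(I)--(III). Write $\mu=\Lambda(e)$ and $\lambda=\Lambda(e+\ell\one_J)$. By
\eqref{eq:gaps}, $G_h(\lambda)$ is obtained from $G_h(\mu)$ by moving the
gap $a_j$ to $a_j+\ell$ for each row index in $J$, and the nongap $a_j$ to
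$a_j-\ell$ for each column index in $J$.

Let $U$ be the space of meromorphic differentials on $D$ which are regular
away from $P$ and vanish to order at least $\gamma$ at $Q$. For $a\geq0$,
let $U_a\subseteq U$ consist of those with a pole of order at most $a+1$.
Let $U^a\subseteq U$ consist of those vanishing to order at least $\gamma+a$
at $Q$. Because $Q$ is not a Weierstrass point, $U_a$ has dimension $a$,
while $U^a$ has codimension $a$. By Serre duality, $a$ is a break exactly
when $U=U_a\oplus U^a$.

Call a subspace $V\subseteq U$ \textbf{suitable} if its pole orders at $P$
are $G_h(\mu)+1$ and its vanishing orders at $Q$ are
$G_h(\lambda)+\gamma-1$. We claim that on any triple close to $(D,P,Q)$, a
suitable subspace exists if and only if (I) holds, and is then unique.

The breaks listed in (I) and (II), together with $0$, remain breaks on nearby
triples. For consecutive breaks $a'<a''$ in this list, put $I=(a',a'']$ and
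$U_I=U_{a''}\cap U^{a'}$. Then $U_I$ has dimension $|I|$, pole orders $I+1$,
and vanishing orders $I+\gamma-1$. Since $h$ is large, the $a_j$ are far
apart. So for each listed break $a$, the sets $G_h(\mu)$ and $G_h(\lambda)$
have the same number $n$ of elements in $[1,a]$. A suitable $V$ meets $U_a$
in dimension $n$ and $U^a$ in dimension $h-n$, and hence is the direct sum
of these intersections. Thus $V=\bigoplus_IV_I$ with $V_I=V\cap U_I$, and we
may treat each interval separately.

On all but three of the intervals, both gap sets contain $I$ or both are
disjoint from it, and $V_I$ is accordingly $U_I$ or $0$. For a row index in
$J$, write $a=a_j$ and $I=[a,a+\ell]$. Then $V_I$ must be a line equal to
both $U_I\cap U_a$ and $U_I\cap U^{a+\ell-1}$. These two lines coincide
exactly when
$$U_a\cap U^{a+\ell-1}=H^0\big(K_D+(a+1)P-(a+2\gamma-3)Q\big)$$
is nonzero. For a column index in $J$, write $a=a_j$ and $I=[a-\ell,a]$.
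Then $V_I$ must be a hyperplane equal to both $U_I\cap U_{a-1}$ and
$U_I\cap U^{a-\ell}$. These coincide exactly when
$$U_{a-1}\cap U^{a-\ell}=H^0\big(K_D+aP-(a+2)Q\big)$$
has dimension at least $\ell$. By Riemann--Roch, this means that $(a+2)Q-aP$
is effective. The claim follows.

Let $(C,P)$ be a dimensionally proper point of $\cM^\mu_{h,1}$. Glue it to
$D$ at $P$, mark $Q$, and set $g=h+\gamma$. For $V$ suitable, the series
$$H^0(K_D)\oplus V\subseteq H^0(K_D+2hP)$$
has orders \eqref{eq:complement} at $P$, with $k=\gamma$, and orders
$G_g(\lambda)-1$ at $Q$. Together with the aspect of Lemma \ref{lem:tail} on
$C$, it forms a refined limit series.

Conversely, any $\mathfrak g^{g-1}_{2g-2}$ with these orders on a nearby
triple is of this form. Indeed, it has $\gamma$ independent sections
vanishing to order at least $2h$ at $P$. So its line bundle is $K_D+2hP$ and
it contains $H^0(K_D)$, and its sections vanishing to order at least
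$\gamma$ at $Q$ form a suitable complement. By the claim and (III), the
space of deformations in Proposition \ref{prop:regen} has dimension at most
$$(3h-2-|\mu|)+(3\gamma-1-3\ell)=3g-3-|\lambda|.$$
Hence $\lambda$ is proper in genus $g$, a contradiction.
\end{proof}

The next lemma selects $J$ in the presence of one relation.

\begin{lem}\label{lem:choice} Let $x$ be an interior point of $\Pi$, and let
$\varphi$ be a linear form with coefficients in $[0,2]$ and $\varphi(x)=1$.
Suppose that $x$ lies on no rational affine hyperplane, except possibly
$\{\varphi=1\}$. Then there is a set $J$, admissible for $\xi(x)$, with
$\varphi(\one_J)>1$.
\end{lem}

\begin{proof} Let $J_0$ index three largest coefficients of $\varphi$. On
the polytope where $0\leq z_j\leq1$ and $\sum z_j\leq3$, the form $\varphi$
attains its maximum at $\one_{J_0}$. Since $x$ is interior to this polytope,
$\varphi(\one_{J_0})>1$. If $x$ lies on no rational hyperplane, we take
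$J=J_0$.

Otherwise, write $\varphi(z)=\sum n_jz_j/t$, where $t\geq1$ and
$0\leq n_j\leq2t$ are integers with no common factor. Let $R$ and $C$ be the
sums of the $n_j$ over the row indices and the column indices. The relations
among the $\xi_j(x)$ are generated by the vector with $m_j=n_j$ for row
indices, $m_j=-n_j$ for column indices, and
$$m_0=C-R-t.$$
Let $S=\{j:n_j>0\}$. If $|S|\geq5$, then $J_0$ satisfies (a) of Definition
\ref{def:admissible}. So assume $|S|\leq4$. Since $x_1+2x_{p+1}<1$, we have
$$t=\sum n_jx_j\leq x_1R+x_{p+1}C<\max\{R,C/2\}.$$
Below, a set with fewer than three elements is completed to a triple using
indices outside $S$. This is possible because $N\geq6$.

First suppose $R>t$. If $S$ consists of four row indices, then $m_0\neq0$
and $J_0$ satisfies (a). If not, form $J$ from all the row indices in $S$,
so that $\varphi(\one_J)=R/t>1$. If $S$ contains no column index, then
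$|m_0|=R+t\geq2$ and (b) holds. If it contains exactly one, then
$C\leq2t<R+t$, so $m_0\neq0$ and (a) holds. If it contains at least two,
then (a) holds as well.

Now suppose $R\leq t$. Then $C>2t$, so $m_0>0$. Form $J$ from three column
indices in $S$ with largest $n_j$, or from all of them if there are fewer.
Then $\varphi(\one_J)\geq3C/(4t)>1$. If $S\not\subseteq J$, then (a) holds.
If $S\subseteq J$, then $R=0$ and $m_0=C-t>t\geq1$, so (b) holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
If $\Lambda(e)$ and $\Lambda(\tilde e)$ are proper in genera $h$ and
$\tilde h$, then $\Lambda(e+\tilde e)$ is proper in genus $h+\tilde h$ by
Corollary \ref{cor:add}. So $\Gamma$ is convex, and each of its points is a
limit of such vectors $e/h$ with $h\to\infty$. By Corollary \ref{cor:box},
$\Gamma$ contains every $x\in\Delta$ with $\sum x_j\leq1/2$. In particular,
its interior meets the interior $\Pi^\circ$ of $\Pi$.

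Suppose that $\Pi\not\subseteq\Gamma$. Then $\partial\Gamma\cap\Pi^\circ$ is
a nonempty open piece of a convex hypersurface. If it contains a point on no
rational affine hyperplane, let $x$ be such a point. Otherwise, by Baire's
theorem, some open part of it is an open subset of a rational hyperplane.
This is then the unique supporting hyperplane of $\Gamma$ there, and we
choose $x$ in that part, lying on no other rational hyperplane.

In either case, let $\varphi$ be a nonzero linear form whose maximum on
$\Gamma$ is attained at $x$. For small $\eta>0$, Proposition \ref{prop:down}
and Corollary \ref{cor:box} show that $\Gamma$ contains
$$x-\eta\one_{\{j\}}\qquad\text{and}\qquad
\frac{x+\eta\one_{\{j\}}}{1+2\eta}.$$
The first point shows that the coefficients of $\varphi$ are nonnegative, so
we can normalize $\varphi(x)=1$. The second then shows that they are at most
$2$. Take $J$ as in Lemma \ref{lem:choice}, and take $d$ in \eqref{eq:gamma}
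so large that $\ell\varphi(\one_J)>\gamma$.

Choose $e/h\to x$ with $h\to\infty$ and $\Lambda(e)$ proper in genus $h$.
For fixed small $\eta>0$ and large $h$, the vectors
$(e+k\ell\one_J)/(h+k\gamma)$ with $0\leq k\leq\eta h$ all lie in the
neighborhood $O$ of Lemma \ref{lem:attach}. Applying that lemma
$\lfloor\eta h\rfloor$ times and passing to the limit, we obtain
$$\frac{x+\eta\ell\one_J}{1+\eta\gamma}\in\Gamma.$$
But $\varphi$ exceeds $1$ at this point, a contradiction.
\end{proof}

\section{General partitions}\label{sec:general}

We now assemble an arbitrary partition from many copies of a single
$\Lambda(e)$. Some rows and columns of $\Lambda(e)$ build the long rows and
columns of the partition, and the remaining rows supply rectangular tiles
for the rest.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\epsilon<1$. Suppose there is a sequence of counterexamples
$(g,\lambda)$ with $g\to\infty$. After passing to a subsequence, we have
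limits $\lambda_i/g\to r_i$ and $\lambda'_i/g\to c_i$ for all $i$. They
satisfy
$$r_1+2c_1\leq1-\epsilon,\qquad\sum_i(r_i+c_i)\leq3-\epsilon.$$
Set $s=1+\epsilon/7$ and $\delta=(1-1/s)/4$. Choose $q\geq3$ with
$\sum_{i>q}(r_i+c_i)<\delta$, and an integer $M\geq6/\epsilon$. Put
$$p=q+M,\qquad\beta=3-\epsilon/2-\sum_{i\leq q}(r_i+c_i),$$
so that $0<\beta/M\leq\epsilon/2$.

Let $x\in\Delta$ have as its row coordinates $r_1,\dots,r_q$ and $M$ copies
of $\beta/M$, arranged in decreasing order, and as its column coordinates
$c_1,\dots,c_q$. Then $(1+\epsilon/6)x\in\Pi$. By Proposition
\ref{prop:long}, there are $e$ and $k$ such that $\Lambda(e)$ is proper in
genus $k$ and $e_j\geq skx_j$ for all $j$. Set $L=\lceil sk\beta/M\rceil$,
and choose $\eta>0$ with $(4q+2M+2L)\eta<\delta$. None of these choices
depends on $g$.

Now let $g$ be large, and put $H=\lfloor\eta g\rfloor$ and
$T=\lceil g/(sk)\rceil$. Let $B$ be the part of $\lambda$ in the square
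$(q,q+H]\times(q,q+H]$. It is disjoint from the first $q$ rows and columns,
so $|B|\leq\beta g$. Starting from the top left corner of the square, lay
out a grid of tiles with $M$ rows and $L$ columns. At most
$\beta g/(ML)\leq T$ tiles are contained in $B$. If $(i,j)\in B$ lies in
none of these, then $(i+M,j+L)\notin B$. So they cover all but at most
$(M+L)H$ boxes of $B$.

Let $\mu^0$ be the partition whose first $q$ rows and first $q$ columns have
length $q+H$, and which has no other boxes. By Corollary \ref{cor:box}, it
is proper in genus $4q(q+H)+1$. For $1\leq t\leq T$, form $\mu^t$ from
$\mu^{t-1}$ as follows. For each $i\leq q$, lengthen the $i$th row by
$\lceil skr_i\rceil$ and the $i$th column by $\lceil skc_i\rceil$. Also add
the next tile contained in $B$, in reading order, if one remains.

The new boxes in the first $q$ columns lie below row $q+H$. They therefore
share no row or column with the other new boxes. Since $e\geq skx$,
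Corollary \ref{cor:add} applies at each step, and $\mu^T$ is proper in genus
$4q(q+H)+1+Tk$.

It remains to count the boxes of $\lambda$ outside $\mu^T$. There are $o(g)$
of them in the first $q$ rows and columns, and at most $(M+L)H$ in $B$.
Every other one lies in a row or column of index greater than $q$ and length
greater than $H$. The number of such rows and columns is bounded
independently of $g$, so they contain at most $\delta g+o(g)$ boxes. By
Corollary \ref{cor:box}, the union of the diagrams $\lambda$ and $\mu^T$ is
proper in every genus from
$$\Big(\frac1s+2\delta+(4q+2M+2L)\eta\Big)g+o(g)\leq(1-\delta)g+o(g)$$
onward. In particular it is proper in genus $g$. By Proposition
\ref{prop:down} so is $\lambda$, a contradiction.
\end{proof}

\section{Examples and further discussion}\label{sec:exs}

We begin with two families at opposite ends of the range of the theorem.

\begin{ex}\label{ex:families} Fix $\epsilon>0$. For large $g$, take as gaps
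$1,\dots,g-3$ and any three further integers at most $(2-\epsilon)g$. The
weight is at most $3(1-\epsilon)g+3$, and Corollary \ref{cor:semigroups}
provides a dimensionally proper Weierstrass point with these gaps.

Similarly, for large $m$ and $m+6\leq F\leq(2-\epsilon)m$, the corollary
applies to the semigroup
$$\{0\}\cup\{m,\dots,m+5\}\cup\{F+1,F+2,\dots\},$$
which has genus $F-6$ and weight $6(F-m-5)$.
\end{ex}

\begin{rem} In both families, the ratio of weight to genus can be
arbitrarily close to $3$. This disproves the conjecture, put forward
tentatively in \S1.1 of \cite{pf1}, that every component of every
Weierstrass stratum has codimension at most $2g$. It also disproves the
variant suggested there with $2g$ replaced by $2g+O(1)$.
\end{rem}

Buchweitz's obstruction \cite{buc} shows that some margin in the primitivity
condition is needed, even for existence.

\begin{ex}\label{ex:buchweitz} Let $g\geq18$ and $c=\lceil3g/2\rceil-5$.
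Consider the gap set
$$\{1,\dots,g-4\}\cup\{c,\ c+1,\ c+3,\ 2g-7\}.$$
Here $m=g-3$ and $F=2m-1$, so the complement is a primitive semigroup. Its
weight is $3c-2g+3<5g/2$. Every integer from $2$ to $3g-11$ is a sum of two
gaps, and the four large gaps contribute ten distinct larger sums. At a
point with these gaps, products of holomorphic differentials would have at
least $3g-2$ distinct vanishing orders. This is impossible, since
$h^0(2K)=3g-3$.
\end{ex}

\begin{rem} Because of the compactness arguments, our proof gives no
explicit value for $g_0$ in Theorem \ref{thm:main}. The construction is also
local on moduli. It produces a component of $\cM_{g,1}^\lambda$ of the
expected dimension, and does not exclude other components of larger
dimension.
\end{rem}

\begin{thebibliography}{Mum83}

\bibitem[ACZ20]{acz}
Yves Andr\'e, Pietro Corvaja, and Umberto Zannier, \emph{The Betti map
associated to a section of an abelian scheme}, Invent. Math. \textbf{222}
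(2020), 161--202, with an appendix by Ziyang Gao.

\bibitem[Buc80]{buc}
Ragnar-Olaf Buchweitz, \emph{On Zariski's criterion for equisingularity and
non-smoothable monomial curves}, preprint, Universit\"at Hannover, 1980.

\bibitem[EH83]{eh83}
David Eisenbud and Joe Harris, \emph{Divisors on general curves and cuspidal
rational curves}, Invent. Math. \textbf{74} (1983), 371--418.

\bibitem[EH86]{eh86}
David Eisenbud and Joe Harris, \emph{Limit linear series: basic theory},
Invent. Math. \textbf{85} (1986), 337--371.

\bibitem[EH87]{eh87}
David Eisenbud and Joe Harris, \emph{Existence, decomposition, and limits of
certain Weierstrass points}, Invent. Math. \textbf{87} (1987), 495--515.

\bibitem[HM98]{hm}
Joe Harris and Ian Morrison, \emph{Moduli of curves}, Graduate Texts in
Mathematics, vol. 187, Springer-Verlag, 1998.

\bibitem[Hur93]{hur}
Adolf Hurwitz, \emph{\"Uber algebraische Gebilde mit eindeutigen
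Transformationen in sich}, Math. Ann. \textbf{41} (1893), 403--442.

\bibitem[Kom91]{kom}
Jiryo Komeda, \emph{On primitive Schubert indices of genus $g$ and weight
$g-1$}, J. Math. Soc. Japan \textbf{43} (1991), 437--445.

\bibitem[Mum83]{mum}
David Mumford, \emph{Tata lectures on theta I}, Progress in Mathematics,
vol. 28, Birkh\"auser, 1983.

\bibitem[Oss13]{oss}
Brian Osserman, \emph{Relative dimension of morphisms and dimension for
algebraic stacks}, arXiv preprint, May 2013.

\bibitem[Pfl18]{pf1}
Nathan Pflueger, \emph{On nonprimitive Weierstrass points}, Algebra Number
Theory \textbf{12} (2018), 1923--1947; arXiv:1608.05666.

\bibitem[Pfl22]{pf2}
Nathan Pflueger, \emph{Linear series with $\rho<0$ via thrifty
lego-building}, arXiv:2201.08869.

\bibitem[Sta80]{sta}
Richard P. Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the
Sperner property}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980),
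168--184.

\end{thebibliography}

\end{document}
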